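\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frC}{\mathfrak{C}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caG}{\mathcal{G}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caW}{\mathcal{W}}
\newcommand{\Xh}{\widehat{X}}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}

\begin{document}

\title[$L^p$-cohomology of arithmetic groups]
{$L^p$-cohomology of arithmetic groups:\\ finiteness at every exponent}
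\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an arithmetic locally symmetric space, with coefficients in a rational representation. We prove that the reduced $L^p$-cohomology of $X$ is finite-dimensional for every $1<p<\infty$. For each exponent and each degree, we also give a necessary and sufficient condition for the unreduced $L^p$-cohomology to be finite-dimensional, in terms of the weighted cohomology of the boundary strata. These results extend the $L^2$ theorems of Borel--Garland and Borel--Casselman to all exponents, including the critical ones, in any $\bbQ$-rank. Siegel modular threefolds are worked out as an example.
\end{abstract}

\maketitle

\section{Introduction}

In 1968, Garland and Hsiang used square integrability to single out classes in the cohomology of an arithmetic group \cite{GH}. The $L^2$-cohomology of a locally symmetric space $X$ soon became an object in its own right. Zucker conjectured that in the Hermitian case it is the intersection cohomology of the Baily--Borel compactification \cite{Z1}. This was proved by Looijenga \cite{L} and by Saper and Stern \cite{SS}.

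Two theorems from 1983 govern the size of this cohomology in general. Borel and Garland showed that the reduced $L^2$-cohomology is always finite-dimensional \cite{BG}. Borel and Casselman showed that the unreduced one can be infinite-dimensional, and described when this happens \cite{BC}. Later Nair \cite{N} identified Franke's weighted $L^2$-cohomology \cite{F} with the weighted cohomology of Goresky, Harder and MacPherson \cite{GHM}.

Much less is known for $p\neq 2$. Zucker proved that for $p$ sufficiently large, the $L^p$-cohomology with constant coefficients is the cohomology of the reductive Borel--Serre compactification \cite{Z2}. Yeganefar treated finite volume manifolds of pinched negative curvature \cite{Y}. The difficulty lies at the critical exponents, where the differential need not have closed range. The theorems of \cite{BG,BC} rest on spectral theory and automorphic forms, and these tools are tied to $p=2$. To our knowledge, in higher $\bbQ$-rank it has remained open whether the reduced $L^p$-cohomology is always finite-dimensional, and in which degrees the range fails to be closed. This paper answers both questions.

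We now fix the setting. Let $G$ be a connected semisimple group over $\bbQ$, let $K$ be a maximal compact subgroup of $G(\bbR)$, and let $\Gamma\subset G(\bbQ)$ be a neat arithmetic subgroup. Put $X=\Gamma\backslash G(\bbR)/K$. A rational representation $E$ of $G$ defines a flat bundle on $X$, which we equip with an admissible metric. Let $\Omega_{(p)}(X;E)$ be the complex of measurable $E$-valued forms $\omega$ such that $\omega$ and $d\omega$ lie in $L^p$, with the graph norm. Its cohomology and its reduced cohomology are
\[
H^k_{(p)}(X;E)=\mathrm{Ker}\,d/\,\mathrm{Im}\,d,\qquad
\overline{H}{}^k_{(p)}(X;E)=\mathrm{Ker}\,d/\,\overline{\mathrm{Im}\,d}.
\]
Our main result is the following.

\medskip
\noindent\textbf{Theorem A.}
\emph{For every $1<p<\infty$ and every $k$, the space $\overline{H}{}^k_{(p)}(X;E)$ is finite-dimensional.}
\medskip

To describe the unreduced cohomology we need some notation. Let $\Delta$ be the set of simple $\bbQ$-roots, and let $\rho$ be the half sum of the positive $\bbQ$-roots with multiplicities. A rational parabolic subgroup $P$ has a unipotent radical $N_P$ with Lie algebra $\frn_P$, a Levi quotient $L_P$ and a split component $A_P$. Its \emph{type} is the set $\Delta_P\subseteq\Delta$ of simple roots that are nontrivial on $A_P$. Let $X_P$ be the locally symmetric space of $L_P$. Write $W^{>}H$ and $W^{\geq}H$ for the two weighted cohomologies attached to the weight $-2\rho/p$. They are finite-dimensional, and they are recalled in Section \ref{sec-weighted}. For $S\subseteq\Delta$, put
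\begin{equation}\label{def-CS}
C_S^j=\bigoplus_{\Delta_P=S}\ \bigoplus_{u+v=j}W^{>}H^u\big(X_P;\,H^v(\frn_P;E)_{-2\rho/p}\big).
\end{equation}
Here $P$ runs over $\Gamma$-conjugacy classes, and the subscript selects a weight space of $A_P$. In particular $C_\emptyset=W^>H(X;E)$.

\medskip
\noindent\textbf{Theorem B.}
\emph{Let $1<p<\infty$.
\begin{itemize}
\item[a)] The space $H^k_{(p)}(X;E)$ is finite-dimensional if and only if it is Hausdorff, if and only if
\begin{equation}\label{criterion}
C_S^j=0\quad\text{whenever } 1\leq k-j\leq |S|.
\end{equation}
\item[b)] If $C_S=0$ for all $S\neq\emptyset$, then
$H_{(p)}(X;E)\cong W^>H(X;E)\cong W^{\geq}H(X;E)$.
This hypothesis holds for all but finitely many $p$.
\item[c)] If $C_S=0$ for all $S$ with $|S|\geq2$, then $\overline{H}_{(p)}(X;E)$ is isomorphic to the image of $W^>H(X;E)\to W^{\geq}H(X;E)$.
\end{itemize}}
\medskip

Away from the critical exponents, part (b) is a consequence of a local computation that goes back to Zucker \cite{Z1,Z2}, and we do not regard it as the new point. The content of the two theorems is at the critical exponents.

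The proof has two ingredients. The first replaces $\Omega_{(p)}(X;E)$ by $\ell^p$ cochains on the faces of an orthant, coupled by restriction maps. For $p=2$, Saper has given a related combinatorial model with infinite-dimensional local cohomology \cite{S}.

The second ingredient is a Poincar\'e inequality on the cube of side $R$, with constant $O(R)$, valid up to finitely many exceptions. We do not prove it at every scale. We show instead that a certain covering number can increase only through the boundary of the cube, while every exception makes it decrease. This bounds the number of exceptions \emph{on average} over dyadic scales, and the averaged bound is suited to induction on the dimension. The selection of good scales is in the spirit of Colding and Minicozzi \cite{CM}. The final cutoff of a primitive of linear growth is a familiar device, see Hitchin \cite{H}. Reduced cohomology of conical ends, and of iterated ones when $p=2$, has been studied by other methods in \cite{DK,KR}.

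We do not obtain a formula for the dimension in Theorem A when $C_S\neq0$ for some $|S|\geq2$. Example \ref{exam-quadrant} shows that the formula of Theorem B(c) can fail for our model complexes. We do not know whether this failure occurs for an arithmetic group.

Section 2 collects the geometric input, and Section 3 constructs the model. Theorems A and B are proved in Sections 4 and 5. Section 6 treats Siegel modular threefolds.

In what follows $\bbN=\{0,1,2,\dots\}$, the exponent $1<p<\infty$ is fixed, and $1/p+1/p'=1$.

\section{Preliminaries}

We use two standard consequences of the open mapping theorem. A finite-dimensional cohomology group of a Banach complex is Hausdorff. A bounded quasi-isomorphism of Banach complexes induces homeomorphisms in cohomology, and hence isomorphisms in reduced cohomology.

\subsection{The reductive Borel--Serre compactification}
The following facts are in \cite{BS}, \cite[\S4]{B}, \cite[\S4]{Z1} and \cite{GHM}. The compactification $\Xh$ is the union of the strata $X_P$, and the closure of $X_P$ is $\Xh_P$. A point $x\in X_P$ has a basis of neighborhoods whose intersections with $X$ have the form
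\begin{equation}\label{chart}
U=(\Gamma_{N}\backslash N)\times B\times\{a\in A_P\mid \alpha(\log a)>R\text{ for }\alpha\in\Delta_P\}.
\end{equation}
Here $N=N_P(\bbR)$, $\Gamma_N=\Gamma\cap N$, and $B$ is a coordinate cube in $X_P$.

Let $\frC=\bigwedge\frn_P^*\otimes E$ be the Chevalley--Eilenberg complex. It is the sum of the subcomplexes $\frC_\beta$ on which $A_P$ has weight $\beta$. In an $N$-invariant frame, an $E$-valued form on $U$ is a function on $\Gamma_N\backslash N$ whose values are $\frC$-valued forms on the other two factors. Up to bounded factors, the metric on those two factors is Euclidean, the $\frC_\beta$ are orthogonal, a fixed vector of $\frC_\beta$ has length $a^{-\beta}$, and the volume density is $a^{-2\rho}$.

A function is called \emph{special} if, near each $x\in X_P$, it is a smooth function of the $B$-coordinate alone. There are special partitions of unity on $\Xh$, and their differentials are bounded. Hence the forms that lie in $L^p$ together with their differential define a complex of fine sheaves on $\Xh$, whose global sections are $\Omega_{(p)}(X;E)$.

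We choose smooth functions $t_\alpha\colon X\to[0,\infty)$, $\alpha\in\Delta$, with the following behavior near each $x\in X_P$. If $\alpha\in\Delta_P$, then $t_\alpha-\alpha(\log a)$ is special. If $\alpha\notin\Delta_P$, then $t_\alpha$ is special. Such functions exist on each chart: take $\alpha(\log a)$ and $0$ respectively. These have the right behavior at the nearby strata $X_Q$, $Q\supseteq P$, because the component of $\log a$ orthogonal to $\fra_Q$ is a function on the symmetric space of $L_Q$. Now patch by a special partition of unity and add a constant. From here on we use $(t_\alpha)_{\alpha\in\Delta_P}$ in place of $\log a$ in \eqref{chart}. This is a bi-Lipschitz change of coordinates.

\subsection{Weighted cohomology}\label{sec-weighted}
Let $\varpi_\alpha^\vee$ be the fundamental coweights, dual to $\Delta$. For a weight $\beta$ of $A_P$ and $\alpha\in\Delta_P$, put
\[
\gamma_\alpha(\beta)=\langle\beta+2\rho/p,\varpi_\alpha^\vee\rangle .
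\]
We call $\beta$ \emph{allowed} if $\gamma_\alpha(\beta)\geq0$ for all $\alpha\in\Delta_P$. In that case put $S(\beta)=\{\alpha\in\Delta_P\mid\gamma_\alpha(\beta)=0\}$.

For $J\subseteq\Delta$, let $\caW_J$ be the sheaf on $\Xh$ of smooth $E$-valued forms whose germ at each $x\in X_P$ lies in
\begin{equation}\label{stalk}
\bigoplus_{\beta\text{ allowed},\ S(\beta)\subseteq J}\Omega_{X_P,x}\otimes\frC_\beta .
\end{equation}
Thus these germs are $N$-invariant and constant along $A_P$. The $\caW_J$ are weighted complexes of special differential forms in the sense of \cite{GHM}. They are fine, their stalks are given by \eqref{stalk}, and their global cohomology is finite-dimensional. By definition,
\[
W^>H(X;E)=H(\Xh;\caW_\emptyset),\qquad W^{\geq}H(X;E)=H(\Xh;\caW_\Delta).
\]
The same definitions apply to $X_P$ and a rational representation of $L_P$.

Put $\caW_{<S}=\sum_{\alpha\in S}\caW_{S\setminus\{\alpha\}}$ and $\caG_S=\caW_S/\caW_{<S}$. The stalks of $\caG_S$ consist of the terms of \eqref{stalk} with $S(\beta)=S$. So $\caG_S$ is supported on the disjoint union of the $\Xh_P$ of type $S$.

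Let $Q\subseteq P$, and let $\beta$ be a weight of $A_Q$ such that $\beta+2\rho/p$ vanishes on $\fra_P$. For $\alpha\in\Delta_Q\setminus S$, the number $\gamma_\alpha(\beta)$ is unchanged if we replace $\varpi_\alpha^\vee$ by its projection orthogonal to $\fra_P$. This projection is a fundamental coweight of $L_P$, and $\rho$ takes the same value on it as the half sum for $L_P$. Hence $\caG_S$ on $\Xh_P$ is the complex $\caW_\emptyset$ of $X_P$, with coefficients in $(\bigwedge\frn_P^*\otimes E)_{-2\rho/p}$. Since $L_P$ is reductive, these coefficients may be replaced by their cohomology. Therefore
\begin{equation}\label{GS}
H(\Xh;\caG_S)=C_S .
\end{equation}

\subsection{Local $L^p$-cohomology}
Regard $\bbN$ as a half-line with vertices $j$ and edges $[j,j+1]$. For $S\subseteq\Delta$, regard $\bbN^S$ as a cubical complex, and as a face of $\bbN^\Delta$. Let $\ell^p(\bbN^S)$ be its complex of $\ell^p$ cochains.

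Fix a smooth partition of unity $(\theta_j)_{j\in\bbN}$ on $[0,\infty)$ with bounded derivatives, such that $\theta_j$ is supported in $(j-1,j+1)$. Send a $0$-cochain $f$ to $\sum_j f(j)\theta_j$, and a $1$-cochain $g$ to $\sum_j g(j)\,d(\sum_{l>j}\theta_l)$. Do this in each variable and pull back by $(t_\alpha)$. We obtain a chain map $f\mapsto\widetilde f$ from cochains on $\bbN^S$ to smooth forms on $X$.

\begin{lemma}\label{lemma-local}
For $U$ as in \eqref{chart}, the map
\[
\bigoplus_{\beta\text{ allowed}}\frC_\beta\otimes\ell^p(\bbN^{S(\beta)})\longrightarrow\Omega_{(p)}(U;E),
\qquad c\otimes f\mapsto c\wedge\widetilde f,
\]
is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Taking the mean over $\Gamma_N\backslash N$ is a bounded projection commuting with $d$. We first show that its kernel is contractible.

Right translation by $g\in N$ acts on forms by $(r_g^*F)(n)=g\cdot F(ng)$. It is uniformly bounded for $g$ in a compact set, because $a^{-1}ga$ stays bounded on $U$. Each left-invariant vector field on $N$ has bounded length on $U$. By Cartan's formula, $1-r_g^*=dh_g+h_gd$, where $h_g$ is bounded in $L^p$, locally uniformly in $g$.

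Choose a compactly supported probability measure $\mu$ on $N$ with continuous density, such that $T_0F(n)=\int F(ng)\,d\mu(g)$ has a strictly positive kernel on $\Gamma_N\backslash N$. Then $T_0$ is a convex combination of the mean, with positive coefficient, and of a doubly stochastic operator. So $T_0$ has norm less than $1$ on forms of mean zero. The operator $T=\int r_g^*\,d\mu(g)$ is triangular for the weight decomposition of $\frC$, with diagonal $T_0$. Thus $\sum_jT^j$ converges on forms of mean zero. Since $1-T$ is homotopic to zero, the claim follows.

The image of the projection is the sum over $\beta$ of the complexes $\frC_\beta$, tensored with the $L^p$ complex of $B\times(R,\infty)^{\Delta_P}$ for the weight $\exp(-\sum_\alpha\gamma_\alpha(\beta)t_\alpha)$. We treat one variable at a time. The operators below are bounded in $L^p$ and commute with differentiation in the other variables.

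If $\gamma_\alpha(\beta)<0$, then $g\,dt\mapsto-\int_t^\infty g$ is a contraction. If $\gamma_\alpha(\beta)>0$, or if the variable is a coordinate of $B$, we use $g\,dt\mapsto\int\theta(u)\int_u^tg\,du$, where $\theta$ is a bump function of integral one. This retracts the complex onto the constants. If $\gamma_\alpha(\beta)=0$, then $f\mapsto\widetilde f$ is a homotopy equivalence. An inverse sends a function to its averages against the bumps $\theta(\cdot-j)$. Indeed, both composites preserve constants and have finite propagation, so each differs from the identity on functions by $hd$, with $h$ bounded. This proves the lemma.
\end{proof}

\section{A cubical model}

Here we reduce both theorems to statements about cochains on $\bbN^\Delta$.

\subsection{$\Delta$-complexes}\label{sec-model}
Let $\Delta$ be any finite set. A \emph{$\Delta$-complex} is a finite-dimensional graded space $C=\bigoplus_{S\subseteq\Delta}C_S$ with a differential
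\[
\partial=\sum_{S'\subsetneq S}\partial_{S'S},\qquad \partial_{S'S}\colon C_S\to C_{S'}.
\]
A \emph{$C$-cochain} is a family, indexed by $S$, of $C_S$-valued cochains on $\bbN^S$. The differential is
\begin{equation}\label{model-d}
d(c\otimes f)=(-1)^{\deg c}\,c\otimes df+\sum_{S'\subsetneq S}\partial_{S'S}c\otimes f|_{\bbN^{S'}}
\qquad(c\in C_S).
\end{equation}
Fix homogeneous bases of the $C_S$. Let $\caL(C)$ be the Banach complex of $\ell^p$ $C$-cochains.

We shall often use operators in one variable. Let $u$ be a chain map on the cochains of $\bbN$ with $(uf)(0)=f(0)$. Let it act in the variable $\alpha$ when $\alpha\in S$, and as the identity when $\alpha\notin S$. This gives a chain map $u_\alpha$ on $C$-cochains.

Suppose that $1-u=dh+hd$ with $(hg)(0)=0$. Let $h$ act in the variable $\alpha$, with the Koszul sign, when $\alpha\in S$, and as zero otherwise. Then $1-u_\alpha=dh_\alpha+h_\alpha d$. Numbering the variables, we get
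\begin{equation}\label{product-homotopy}
1-\prod_\alpha u_\alpha=d\mathsf{h}+\mathsf{h}d,\qquad
\mathsf{h}=\sum_\alpha h_\alpha\prod_{\alpha'<\alpha}u_{\alpha'}.
\end{equation}
For $\ell^p$ norms with product weights, the norms of these operators are controlled by those of $u$ and $h$.

\subsection{The comparison}

\begin{prop}\label{prop-model}
The spaces \eqref{def-CS} form a $\Delta$-complex $C$ with the following properties.
\begin{itemize}
\item[a)] $H(C)=W^{\geq}H(X;E)$, and the inclusion $C_\emptyset\subseteq C$ induces the natural map from $W^>H(X;E)$.
\item[b)] $H^k_{(p)}(X;E)\cong H^k(\caL(C))$ as topological vector spaces, for all $k$.
\end{itemize}
\end{prop}
\begin{proof}
We construct $\partial$ together with a chain map $\psi\colon C\to\caW_\Delta(\Xh)$. We require that $\psi(C_S)\subseteq\caW_S(\Xh)$, and that $\psi$ induce the identification \eqref{GS}. Use induction on $|S|$.

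Filtering by cardinality shows that $\bigoplus_{S'\subsetneq S}C_{S'}\to\caW_{<S}(\Xh)$ is a quasi-isomorphism. Represent a basis vector $c\in C_S$ by a cocycle of $\caG_S$, and lift it to $\phi\in\caW_S(\Xh)$. Then $d\phi$ is a cocycle in $\caW_{<S}(\Xh)$. So $d\phi=\psi(c')+d\phi'$, where $c'\in\bigoplus_{S'\subsetneq S}C_{S'}$ is closed and $\phi'\in\caW_{<S}(\Xh)$. Put $\psi(c)=\phi-\phi'$ and $\partial c=c'$. This completes the construction and gives (a).

Choose $\kappa>0$ smaller than all the positive numbers $\gamma_\alpha(\beta)$ that occur. Let $T_S$ be the complex of cochains on $\bbN^\Delta$ that lie in $\ell^p$ after multiplication by $\exp(-\kappa\sum_{\alpha\notin S}t_\alpha)$. Note that $T_S\subseteq T_{S'}$ when $S'\subseteq S$. The operator $hg(j)=\sum_{l<j}g(l)$ is bounded for the weight $e^{-\kappa j}$. Hence restriction $T_S\to\ell^p(\bbN^S)$ is a homotopy equivalence, and constant extension is an inverse.

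Consider the Banach complex
\[
\caL'=\bigoplus_SC_S\otimes T_S\subseteq C\otimes T_\emptyset .
\]
Restriction gives a bounded chain map $\caL'\to\caL(C)$. It is a quasi-isomorphism, by the filtration by $|S|$.

Next let $\caF=\sum_S\caW_S\otimes T_S\subseteq\caW_\Delta\otimes T_\emptyset$, with algebraic tensor products. This is a complex of fine sheaves. By \eqref{stalk}, its stalk at $x\in X_P$ is
\[
\caF_x=\bigoplus_{\beta\text{ allowed}}\Omega_{X_P,x}\otimes\frC_\beta\otimes T_{S(\beta)}.
\]
So $\caF$ has a finite filtration with quotients $\caG_S\otimes T_S$. Since $\Xh$ is compact, global sections commute with tensoring by $T_S$. It follows that $\psi\otimes1\colon\caL'\to\caF(\Xh)$ is a quasi-isomorphism.

Finally, $\phi\otimes f\mapsto\phi\wedge\widetilde f$ maps $\caF$ to the sheaf of $L^p$ forms. Indeed, on a chart the $dt_\alpha$ are bounded, and so are the $t_\alpha$ with $\alpha\notin\Delta_P$. For a term of weight $\beta$, the $L^p$ norm is therefore bounded by the $\ell^p$ norm of $f$ with weight $\exp(-\sum_{\alpha\in\Delta_P}\gamma_\alpha(\beta)t_\alpha)$, taken over a region where the other variables are bounded. This is controlled by the norm of $T_{S(\beta)}$.

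The source of the map in Lemma \ref{lemma-local} embeds in $\caF_x$ by constant extension, and this embedding is a quasi-isomorphism. By that lemma, our map of sheaves is a quasi-isomorphism on every stalk. It is then a quasi-isomorphism on global sections. The composite $\caL'\to\Omega_{(p)}(X;E)$ is bounded, since it involves only finitely many forms $\psi(c)$. This proves (b).
\end{proof}

\section{Proof of Theorem A}

By Proposition \ref{prop-model}, Theorem A is a special case of the next result.

\begin{thm}\label{thm-model}
For every $\Delta$-complex $C$, the reduced cohomology of $\caL(C)$ is finite-dimensional.
\end{thm}

\subsection{Dyadic cubes}\label{sec-dyadic}
Give the vertex $j$ of $\bbN$ the weight $2^{j/p}$, and give the edge $[j,j+1]$ the weight $2^{j/p-j}$. Give a cell of $\bbN^S$ the product weight. The \emph{dyadic norm} of a $C$-cochain is its $\ell^p$ norm after multiplication by these weights.

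\begin{lemma}\label{lemma-dyadic}
There are linear operators $\sfa,\sfb,\mathsf{h}$ on $C$-cochains with the following properties.
\begin{itemize}
\item[a)] $\sfa$ and $\sfb$ are chain maps, and $1-\sfb\sfa=d\mathsf{h}+\mathsf{h}d$.
\item[b)] $\sfa$ is bounded from the $\ell^p$ norm to the dyadic norm, and $\sfb$ is bounded in the other direction. The values of $\sfb x$ on $[0,2^i-1]^\Delta$ depend only on the values of $x$ on $[0,i]^\Delta$.
\item[c)] The $\ell^p$ norm of $\mathsf{h}\omega$ on $[0,R]^\Delta$ is $O(R)\|\omega\|_p$ for $R\geq1$.
\end{itemize}
\end{lemma}
\begin{proof}
By Section \ref{sec-model}, it is enough to treat one variable. Let $I_j=\{2^j-1,\dots,2^{j+1}-2\}$. For a $0$-cochain $f$, let $\sfa f(j)$ be the mean of $f$ over $I_j$. Let $\sfb f$ be the piecewise linear function with $\sfb f(2^j-1)=f(j)$.

Both maps preserve constants and the value at $0$. They therefore extend uniquely to chain maps, and $h\,df=f-\sfb\sfa f$ defines a homotopy with $(hg)(0)=0$.

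For a $1$-cochain $g$, the value of $\sfa g$ on $[j,j+1]$ and the values of $hg$ on $I_j$ are bounded by the sum of $|g|$ over the edges within $I_j\cup I_{j+1}$. Also, $\sfb g$ spreads the value $g(j)$ evenly over $2^j$ edges. The estimates now follow from H\"older's inequality.
\end{proof}

For $i\geq1$, let $V_i$ be the space of $C$-cochains on $[0,i]^\Delta$. We give it the dyadic norm and the rescaled differential
\[
D=2^id.
\]
The \emph{outer boundary} of the cube is the union of the faces on which some coordinate equals $i$. Let $\Lambda_i$ be the complex of $C$-cochains on the outer boundary. Let $\pi\colon V_i\to\Lambda_i$ be the restriction, with kernel $V_i^0$.

Extension by zero $\sigma\colon\Lambda_i\to V_i$ is isometric. Its failure to commute with $D$ involves only edges $[i-1,i]$. The weight of such an edge is at most $2^{1-i}$ times the weight of the vertex $i$. Hence
\begin{equation}\label{phi}
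D\sigma=\sigma D+\varphi,\qquad \varphi(\Lambda_i)\subseteq V_i^0,\qquad \|\varphi\|\leq c_0,
\end{equation}
with $c_0$ independent of $i$. No bound on $D$ itself will be needed.

\subsection{Tame sequences}
Let $(V,D)$ be a finite-dimensional normed complex, and let $\lambda,\varepsilon,\delta>0$. Define $\caN(V;\lambda,\varepsilon,\delta)$ as the least number $\caN$ with the following property. In each degree, the set
\[
\{x\mid \|x\|\leq1,\ \|Dx\|\leq\delta\}
\]
can be partitioned into at most $\caN$ classes, such that any two elements of a class differ by $Du+v$ with $\|u\|\leq\lambda$ and $\|v\|\leq\varepsilon$.

A sequence $(V_i)$ of such complexes is \emph{tame} if there is $\lambda\geq1$ such that, for every $\varepsilon>0$, there is $\delta>0$ with
\[
\sum_{i\leq I}\log\caN(V_i;\lambda,\varepsilon,\delta)=O(I)\qquad(I\to\infty).
\]
It is essential that $\lambda$ does not depend on $\varepsilon$. A sequence of bounded dimension is tame.

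\begin{lemma}\label{lemma-extension}
Let $V_i=V_i'\oplus V_i''$ be an $\ell^p$ sum, with differential
\[
D(x',x'')=(D'x'+\varphi x'',D''x''),
\]
where $\|\varphi\|\leq c$ for all $i$. Suppose that $(V_i'')$ is tame. Then $(V_i)$ is tame if and only if $(V_i')$ is tame.
\end{lemma}
\begin{proof}
In each direction we make two successive partitions, so the logarithms of the numbers of classes add. Let $\lambda$ work for the two sequences assumed to be tame. Given $\varepsilon$, we choose $\varepsilon_1\leq\varepsilon$ small enough, and then $\delta$ small enough.

Assume that $(V_i')$ is tame, and consider the $x\in V_i$ with $\|x\|\leq1$ and $\|Dx\|\leq\delta$. Partition them according to $x''$, with error $\varepsilon_1$. Fix $x_0$ in each class, and write $x''-x_0''=D''u+v$. Then
\[
x-x_0=D(0,u)+(y,v),\qquad y=x'-x_0'-\varphi u.
\]
We have $\|y\|\leq\lambda_1:=2+c\lambda$ and $\|D'y\|\leq2\delta+c\varepsilon_1$. So we may subdivide according to $y/\lambda_1$, with error $\varepsilon$. Two elements of a final class differ by the image under $D$ of a vector of norm at most $(\lambda_1+2)\lambda$, plus an error of norm at most $(\lambda_1+2)\varepsilon$.

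Assume that $(V_i)$ is tame, and consider the $x\in V_i'$ with $\|x\|\leq1$ and $\|D'x\|\leq\delta$. Partition them in $V_i$, with error $\varepsilon_1$. In each class write
\[
x-x_0=D(u',u'')+(v',v'').
\]
Then $\|u''\|\leq\lambda$ and $\|D''u''\|=\|v''\|\leq\varepsilon_1$. So we may subdivide according to $u''/\lambda$. For two elements of a final class, $u_1''-u_2''=D''w+z$ with $\|w\|\leq\lambda^2$ and $\|z\|\leq\lambda\varepsilon$. Since $\varphi D''=-D'\varphi$, we get
\[
x_1-x_2=D'(u_1'-u_2'-\varphi w)+(\varphi z+v_1'-v_2').
\]
The first bracket has norm at most $2\lambda+c\lambda^2$, and the second has norm at most $(c\lambda+2)\varepsilon$.
\end{proof}

\subsection{The growth of covering numbers}
We return to the complexes of Section \ref{sec-dyadic}. Fix a degree $k$. On the exact elements of $V_i^k$, define a second norm
\[
|\omega|_i=\min\{\|\eta\|\mid D\eta=\omega\}.
\]
Let $A_i$ be the set of exact $\omega\in V_i^k$ with $\|\omega\|\leq1$. Let $\cov_i(\tau)$ be the least number of classes in a partition of $A_i$ into sets of $|\cdot|_i$-diameter at most $\tau$. Let $\sep_i(\tau)$ be the largest size of a subset of $A_i$ whose mutual $|\cdot|_i$-distances exceed $\tau$. Then
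\begin{equation}\label{cov-sep}
\sep_i(\tau)\leq\cov_i(\tau)\leq\sep_i(\tau/2).
\end{equation}

\begin{lemma}\label{lemma-growth}
Suppose that $(\Lambda_i)$ is tame. Then there is $\tau>0$, the same for all $k$, such that the numbers $q_i=\cov_i(\tau/100)/\cov_i(\tau)$ satisfy
\[
\sum_{i\leq I}\log q_i=O(I).
\]
\end{lemma}
\begin{proof}
Let $\lambda$ be the constant for $(\Lambda_i)$. Fix $m$ with $2^m\geq100(c_0\lambda+5)$.

Let $r\colon V_{i+m}\to V_i$ be the restriction. Let $\iota\colon V_i\to V_{i+m}$ be the constant extension, given in one variable by $\iota f(j)=f(\min(i,j))$ and by zero on the new edges. Both maps commute with $d$. In one variable, $hg(j)=\sum_{i\leq l<j}g(l)$ is a homotopy from $\iota r$ to the identity. By \eqref{product-homotopy} and a comparison of weights, there is $c_m\geq1$, independent of $i$, such that
\[
\|\iota x\|\leq\|x\|+c_m\|\pi x\|,\qquad
1-\iota r=d\mathsf{h}+\mathsf{h}d,\qquad \|\mathsf{h}\|\leq c_m2^i.
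\]
If $\omega\in V_{i+m}^k$ is exact and $r\omega=D\eta$ in $V_i$, then $\omega=d(2^i\iota\eta+\mathsf{h}\omega)$. Therefore
\begin{equation}\label{extend}
|\omega|_{i+m}\leq2^{-m}\big(\|\eta\|+c_m\|\pi\eta\|+c_m\|\omega\|\big).
\end{equation}

Put $\varepsilon=1/c_m$, and take the corresponding $\delta$ for $(\Lambda_i)$. Write $\caN_i=\caN(\Lambda_i;\lambda,\varepsilon,\delta)$, and let $\tau=\max(2c_m,2/\delta)$.

Partition $A_{i+m}$ into at most $\cov_i(\tau)$ classes according to $r\omega$. Fix $\omega_0$ in each class. For $\omega$ in that class, choose $\eta_\omega\in V_i$ with
\[
D\eta_\omega=r(\omega-\omega_0),\qquad\|\eta_\omega\|\leq\tau.
\]
The element $\pi\eta_\omega/\tau$ has norm at most $1$, and its image under $D$ has norm at most $2/\tau\leq\delta$. Subdivide each class into at most $\caN_i$ parts according to this element.

Let $\omega,\omega'$ lie in the same part, and put $\eta=\eta_\omega-\eta_{\omega'}$. Then $\pi\eta=D\xi+\nu$ with $\|\xi\|\leq\lambda\tau$ and $\|\nu\|\leq\varepsilon\tau$. By \eqref{phi},
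\[
\eta':=\eta-D\sigma\xi=(\eta-\sigma\pi\eta)+\sigma\nu-\varphi\xi .
\]
Thus $D\eta'=r(\omega-\omega')$, $\pi\eta'=\nu$ and $\|\eta'\|\leq(3+c_0\lambda)\tau$. Now \eqref{extend} gives
\[
|\omega-\omega'|_{i+m}\leq2^{-m}(c_0\lambda+5)\tau\leq\tau/100 .
\]
We have shown that
\[
\cov_{i+m}(\tau/100)\leq\caN_i\cdot\cov_i(\tau).
\]
Take logarithms and sum over $i\leq I$. Since all covering numbers are at least $1$, we obtain
\[
\sum_{i\leq I}\log q_i\leq\sum_{i\leq m}\log\cov_i(\tau/100)+\sum_{i\leq I}\log\caN_i=O(I).\qedhere
\]
\end{proof}

The next lemma shows that the ratio $q_i$ controls the two ways in which the Poincar\'e inequality on $V_i$ can fail.

\begin{lemma}\label{lemma-ratio}
Put $s=\tau/8$, and let $l\geq1$.
\begin{itemize}
\item[a)] $A_i$ is covered by at most $q_i^l$ translates of $2^{-l}A_i+\{\omega\mid|\omega|_i\leq2s\}$.
\item[b)] The exact $\omega$ with $|\omega|_i\leq1$ and $\|\omega\|\leq8^{-l}/s$ can be partitioned into at most $q_i^l$ classes of $|\cdot|_i$-diameter at most $2\cdot4^{-l}$.
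\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{cov-sep}, we have $\sep_i(\tau/100)\leq q_i\,\sep_i(\tau/2)$. Fix a set $Y\subseteq A_i$ of size $\sep_i(\tau/2)$ whose mutual distances exceed $\tau/2$.

(a) Let $Z\subseteq A_i$ be a set such that no difference of two distinct elements lies in $\frac12A_i+\{|\cdot|_i\leq s\}$. Consider the points $\frac12(z+y/4)\in A_i$, with $z\in Z$ and $y\in Y$. Suppose that two of them are at distance at most $s/2$. Then $z=z'$ by the choice of $Z$. Hence $|y-y'|_i\leq4s=\tau/2$, and $y=y'$. Since $s/2>\tau/100$, we get $|Z||Y|\leq\sep_i(\tau/100)$. So $|Z|\leq q_i$.

Taking $Z$ maximal gives $A_i\subseteq Z+\frac12A_i+\{|\cdot|_i\leq s\}$. Iterate this inclusion $l$ times.

(b) Let $Z\subseteq A_i\cap\{|\cdot|_i\leq s\}$ have mutual distances greater than $s/4$. The points $\frac12(z+y)$ lie in $A_i$. If $y\neq y'$, two of them are at distance greater than $\frac12(\tau/2-2s)=s$. If $y=y'$ and $z\neq z'$, they are at distance greater than $s/8$. Since $s/8>\tau/100$, we again get $|Z|\leq q_i$.

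After rescaling, this has the following consequence for every $\mu>0$. Any set of exact elements with $|\omega|_i\leq\mu$ and $\|\omega\|\leq\mu/s$ is covered by at most $q_i$ balls of $|\cdot|_i$-radius $\mu/4$, with centers in the set. Apply this $l$ times, subtracting the center at each step. After $j\leq l$ steps, the remainders satisfy
\[
|\omega|_i\leq4^{-j},\qquad\|\omega\|\leq2^j8^{-l}/s\leq4^{-j}/s.
\]
So each step is legitimate, and (b) follows.
\end{proof}

\begin{prop}\label{prop-tame}
For every $\Delta$-complex $C$, the sequences $(\Lambda_i)$, $(V_i)$ and $(V_i^0)$ are tame.
\end{prop}
\begin{proof}
We use induction on $|\Delta|$. For $\Delta=\emptyset$ the dimensions are bounded.

To a cell of the outer boundary, attach the nonempty set $J$ of coordinates that are constantly equal to $i$ on it. Filter $\Lambda_i$ by $|J|$. Up to a scalar factor in the norm, the piece indexed by $J$ is the complex $V_i^0$ attached to the $(\Delta\setminus J)$-complex $\bigoplus_{S\supseteq J}C_S$. The components of $D$ between different pieces are uniformly bounded, as in \eqref{phi}. So $(\Lambda_i)$ is tame, by the induction hypothesis and Lemma \ref{lemma-extension}.

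Lemmas \ref{lemma-growth} and \ref{lemma-ratio} now apply in every degree. Fix $l\geq1$, and put $\delta=8^{-l}/s$. We partition the $x\in V_i^k$ with $\|x\|\leq1$ and $\|Dx\|\leq\delta$ in three steps.

First apply Lemma \ref{lemma-ratio}(b), in degree $k+1$, to $Dx$. Fix $x_0$ in each class. Then $x-x_0=z+y$, where $Dz=0$, $\|y\|\leq2^{-l}$ and $\|z\|\leq3$.

Next, evaluation at the origin shows that $H(V_i)\cong H(C)$. To see this, apply \eqref{product-homotopy} with $hg(j)=\sum_{j'<j}g(j')$. So the cohomology of $V_i$, with its quotient norm, has bounded dimension. We subdivide according to the class of $z$, into a number of parts that depends only on $l$ and $C$. Fixing $z_0$ in each part, we can arrange that $z-z_0=e+y'$, where $e$ is exact, $\|y'\|\leq2^{-l}$ and $\|e\|\leq7$.

Finally, subdivide by applying Lemma \ref{lemma-ratio}(a) to $e/7$. Two elements of a final class differ by $Du+v$, with
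\[
\|u\|\leq28s,\qquad\|v\|\leq18\cdot2^{-l}.
\]
The bound on $u$ does not depend on $l$. By Lemma \ref{lemma-growth}, the logarithms of the numbers of classes have sum $O(I)$ over $i\leq I$. Thus $(V_i)$ is tame. Then $(V_i^0)$ is tame by \eqref{phi} and Lemma \ref{lemma-extension}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-model}}
Suppose that the reduced cohomology is infinite-dimensional in degree $k$. By Riesz's lemma, there are cocycles $\omega_1,\omega_2,\dots$ in $\caL(C)$ of norm at most $2$, whose reduced classes are at mutual distance at least $1$.

Choose $\varepsilon$ with $2\|\sfa\|\|\sfb\|\varepsilon\leq1/2$. By Proposition \ref{prop-tame}, there are $\lambda$, $\delta$ and an integer $M$ such that $\caN(V_i;\lambda,\varepsilon,\delta)\leq M$ for infinitely many $i$. For each such $i$, two of the cocycles $\sfa\omega_j/(2\|\sfa\|)$, $1\leq j\leq M+1$, have restrictions in the same class. One pair occurs for infinitely many $i$. Let $\omega$ be the difference of the corresponding $\omega_j$.

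For these $i$, we have $\sfa\omega=2^idu_i+v_i$ on $[0,i]^\Delta$, where $u_i$ is bounded and $\|v_i\|\leq2\|\sfa\|\varepsilon$. Put $R=2^i-1$. By Lemma \ref{lemma-dyadic}, on the cube $[0,R]^\Delta$ we have
\[
\omega=d\eta_R+\nu_R,\qquad \eta_R=\mathsf{h}\omega+2^i\sfb u_i,\qquad \nu_R=\sfb v_i .
\]
On that cube, $\|\eta_R\|_p=O(R)$ and $\|\nu_R\|_p\leq1/2$.

Let $\chi_R\colon\bbN^\Delta\to[0,1]$ equal $1$ on $[0,R/3]^\Delta$, vanish outside $[0,2R/3]^\Delta$, and have Lipschitz constant $O(1/R)$. Let it act on a cell through its value at the lowest vertex. This action commutes with restriction to the faces $\bbN^S$. So the commutator $[d,\chi_R]$ has norm $O(1/R)$, and for large $R$ its image vanishes on $[0,R/4]^\Delta$. We have
\[
d(\chi_R\eta_R)=\chi_R\omega-\chi_R\nu_R+[d,\chi_R]\eta_R .
\]
The last term is bounded in $\ell^p$ and its support goes to infinity. Since $p>1$, it tends weakly to zero. The first term tends to $\omega$. Along a subsequence, $\chi_R\nu_R$ tends weakly to some $\nu$ with $\|\nu\|_p\leq1/2$.

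Hence $\omega-\nu$ lies in the weak closure of the image of $d$, which equals its norm closure. So the reduced class of $\omega$ has norm at most $1/2$, a contradiction. This proves Theorem \ref{thm-model}, and with it Theorem A. \qed

\section{Proof of Theorem B}

By Proposition \ref{prop-model}, we may work in $\caL(C)$. Filter it by $|S|$. The graded pieces are the complexes $C_S\otimes\ell^p(\bbN^S)$.

\subsection{The criterion for closed range}
For $S\neq\emptyset$, the complex $\ell^p(\bbN^S)$ has cohomology only in degrees $1,\dots,|S|$. If \eqref{criterion} holds, then $H^k(\caL(C))$ is therefore a quotient of $C_\emptyset^k$. It is then finite-dimensional, and so Hausdorff.

Suppose that \eqref{criterion} fails. Choose a maximal $S$ for which there is $j$ with $C_S^j\neq0$ and $1\leq k-j\leq|S|$. For $S'\supsetneq S$ we have $1\leq k-(j-1)\leq|S'|$. So maximality gives
\begin{equation}\label{maximal}
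C_{S'}^{j-1}=0\qquad(S'\supsetneq S).
\end{equation}

Choose $c\in C_S^j$ and a functional $c^*$ on $C_S^j$ with $c^*(c)=1$. Choose $I\subseteq S$ with $|I|=k-j$, an element $\alpha\in I$, and a nonzero real function $\phi\in C_c^\infty((0,\infty)^S)$.

Let $u_n$ be the cochain on $\bbN^S$ with value $\phi(t/n)$ on the cell spanned by the directions $I\setminus\{\alpha\}$ at the vertex $t$, and zero on the other cells. Let $w_n$ be the chain with coefficient $(\partial\phi/\partial t_\alpha)(t/n)$ on the cell spanned by the directions $I$ at $t$, and zero on the other cells. Put $x_n=c\otimes u_n$ and $y_n=c^*\otimes w_n$.

For large $n$, the cochain $u_n$ vanishes on the proper faces of $\bbN^S$. Hence $dx_n=\pm c\otimes du_n$. By \eqref{maximal}, the transpose of $d$ satisfies $d^{\,t}y_n=\pm c^*\otimes d^{\,t}w_n$. It follows that
\[
\|dx_n\|_p=O(n^{|S|/p-1}),\qquad \|d^{\,t}y_n\|_{p'}=O(n^{|S|/p'-1}),
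\]
while
\[
|\langle dx_n,y_n\rangle|\sim n^{|S|-1}\int(\partial\phi/\partial t_\alpha)^2 .
\]
If the image of $d$ in degree $k$ were closed, we could write $dx_n=dx_n'$ with $\|x_n'\|_p=O(\|dx_n\|_p)$. Then
\[
\langle dx_n,y_n\rangle=\langle x_n',d^{\,t}y_n\rangle=O(n^{|S|-2}),
\]
which is impossible. So $H^k(\caL(C))$ is not Hausdorff. This proves Theorem B(a).

\subsection{Identification with weighted cohomology}
If $C_S=0$ for all $S\neq\emptyset$, then $\caL(C)=C_\emptyset=C$. A nonzero $C_S$ with $S\neq\emptyset$ requires $-2\rho/p$ to be a weight of $A_P$ on $H(\frn_P;E)$ for some proper $P$. This happens for only finitely many $p$. So Theorem B(b) holds.

Now assume that $C_S=0$ for $|S|\geq2$, and put $C'=\bigoplus_\alpha C_{\{\alpha\}}$. Then
\[
\caL(C)=C_\emptyset\oplus\big(C'\otimes\ell^p(\bbN)\big),\qquad
d(c\otimes f)=f(0)\,\partial c\pm c\otimes df
\]
for $c\in C'$ and a $0$-cochain $f$. Let $T^1$ be the space of $\ell^p$ $1$-cochains on $\bbN$. Since $d$ is injective on $\ell^p$ $0$-cochains, the cocycles are $C_\emptyset\oplus(C'\otimes T^1)$.

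The map $f\mapsto(f(0),df)$ has dense image in $\bbC\oplus T^1$. Indeed, a functional annihilating the image is given on $T^1$ by a constant sequence in $\ell^{p'}$, so it vanishes. Hence the closure of the coboundaries is $\partial C'\oplus(C'\otimes T^1)$. The reduced cohomology is thus $C_\emptyset/\partial C'$, which is the image of $C_\emptyset$ in $H(C)$. Proposition \ref{prop-model}(a) now gives Theorem B(c). \qed

\begin{example}\label{exam-quadrant}
Let $\Delta=\{1,2\}$. Take $C_\Delta=\bbC$ in degree $0$ and $C_\emptyset=\bbC$ in degree $1$, with $\partial$ the identity and the other $C_S$ zero. Then $H(C)=0$.

For $p<2$, the Sobolev inequality on the quadrant gives $|f(0)|\leq\mathrm{const}\cdot\|df\|_p$ for $f\in\ell^p$. So the generator of $C_\emptyset$ is not a limit of coboundaries, and the reduced cohomology of $\caL(C)$ is nonzero. Thus Theorem \ref{thm-model} cannot be proved by comparing $\caL(C)$ with the image of $C_\emptyset$ in $H(C)$. \qed
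\end{example}

\section{Siegel modular threefolds}

Let $G=Sp_4$ and $E=\bbC$. Let $\Gamma$ be the principal congruence subgroup of $Sp_4(\bbZ)$ of level $N\geq4$. In the usual coordinates, $\rho=(2,1)$. The coweights of the Klingen and Siegel parabolic subgroups are $(1,0)$ and $(\frac12,\frac12)$.

By Kostant's theorem \cite{Ko}, the irreducible constituents of $H(\frn_P;\bbC)$ have highest weights $w\rho-\rho$ and lie in degree $\ell(w)$. Here $w$ runs over the minimal coset representatives. Such a constituent enters \eqref{def-CS} exactly when $w\rho=(1-2/p)\rho$ on $\fra_P$. This never happens for the Borel subgroup, since $|1-2/p|<1$. For the maximal parabolic subgroups, the solutions are as follows.

\begin{center}
\begin{tabular}{l|c|c|c|c}
$P$ & $w\rho$ & $\ell(w)$ & $SL_2$-module & $p$\\ \hline
Klingen & $(1,2)$ & $1$ & $\mathrm{Sym}^1$ & $4$\\
Siegel & $(2,-1)$ & $1$ & $\mathrm{Sym}^2$ & $3$\\
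Siegel & $(1,-2)$ & $2$ & $\mathrm{Sym}^2$ & $3/2$\\
Klingen & $(-1,2)$ & $2$ & $\mathrm{Sym}^1$ & $4/3$
\end{tabular}
\end{center}

In each case $X_P$ is the modular curve of level $N$. For $r\geq1$, the weight truncation on this curve keeps only the invariants of $\mathrm{Sym}^r$ at the cusps. So $W^>H(X_P;\mathrm{Sym}^r)$ is the parabolic cohomology. By the Eichler--Shimura isomorphism, it lies in degree one, and its dimension is twice that of the space of cusp forms of weight $r+2$. Nonzero cusp forms of weights $3$ and $4$ exist in every level $N\geq4$.

Each row of the table therefore contributes to $C_S^j$ with $|S|=1$ and $j=\ell(w)+1$. Theorem B yields the following.

\begin{prop}
The space $H^k_{(p)}(X;\bbC)$ is infinite-dimensional exactly when $(p,k)$ is one of
\[
(4,3),\qquad(3,3),\qquad(3/2,4),\qquad(4/3,4).
\]
For every $1<p<\infty$, the reduced cohomology is isomorphic to the image of $W^>H(X;\bbC)\to W^{\geq}H(X;\bbC)$.
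\end{prop}

The weight truncation does not change on the interval $3/2<p<3$. There the $L^p$-cohomology equals the $L^2$-cohomology, and so it is the intersection cohomology of the Baily--Borel compactification. For $p>4$, only $H^0(\frn_P;\bbC)$ survives the truncation, and we recover the cohomology of $\Xh$ as in \cite{Z2}.

\end{document}
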